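\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\Stab}{Stab}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

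\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\begin{document}

\title[Quasi-isometries and irreducibility]{Boundary functions, quasi-isometries, and irreducibility of monodromies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A free-by-cyclic group may have many monodromies, but whether they are fully irreducible and atoroidal depends only on the group. We prove Mutanguha's conjecture that it depends only on the quasi-isometry type of the group. More generally, we show that every quasi-isometry between hyperbolic free-by-cyclic groups without cyclic splittings preserves a canonical malnormal family of sub-mapping tori. We recover this family from the continuous functions on the boundary whose quadratic variation diverges slowly. It follows that lamination depth is a quasi-isometry invariant of hyperbolic free-by-cyclic groups.
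\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group of finite rank at least two. A basic problem about the free-by-cyclic group $G=F\rtimes_\phi\Z$ is to decide how much of the dynamics of the monodromy $\phi$ is visible in the geometry of $G$. The model result is Brinkmann's theorem that $G$ is hyperbolic exactly when $\phi$ is atoroidal \cite{Bri}.

For hyperbolic $G$, Dowdall, Kapovich and Leininger \cite{DKL2} proved that full irreducibility of the monodromy is constant on each component of the BNS-invariant, and asked whether it depends only on $G$. Mutanguha \cite{Mut1} showed that it does, by characterizing it in terms of subgroups. Call $H\le G$ a \emph{sub-mapping torus} if $H\cap F$ is nontrivial and finitely generated and $H\not\le F$. Then an atoroidal $\phi$ is fully irreducible if and only if every sub-mapping torus has finite index \cite[Theorem 4.3]{Mut1}. A quasi-isometry has no evident reason to respect subgroups. Our purpose is to show that it respects enough of them.

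By a \emph{malnormal system} we mean a union of finitely many conjugacy classes (possibly none) of proper malnormal sub-mapping tori, in which distinct members intersect trivially. Write $\cM\sqsubseteq\cM'$ if each member of $\cM$ lies in a member of $\cM'$. Suppose that $G$ is hyperbolic and does not split over $\Z$. Dowdall, Guerch, Gupta, Mutanguha and Uyanik \cite{DGGMU} proved that there are then finitely many maximal malnormal systems $\cM_1,\dots,\cM_k$, namely the mapping tori of the nonattracting subgroup systems of the maximal orbits of attracting laminations. Let $\cD(G)$ be the malnormal system formed by the noncyclic intersections $M_1\cap\dots\cap M_k$ with $M_j\in\cM_j$.

\begin{theorem}\label{T:pattern}
Let $q\colon G\to G'$ be a quasi-isometry between hyperbolic free-by-cyclic groups that do not split over $\Z$. Then there is a bijection $H\mapsto H'$ from $\cD(G)$ to $\cD(G')$ such that $q(H)$ is at finite Hausdorff distance from $H'$. Moreover, $\cD(G)$ is empty if and only if the monodromy of $G$ is fully irreducible.
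\end{theorem}

The main application settles the quasi-isometry invariance conjecture of \cite{Mut1}. The conjecture is phrased there for irreducible atoroidal automorphisms, which are the same as fully irreducible atoroidal ones \cite[Corollary B.4]{DKL1}.

\begin{theorem}\label{T:iwip}
Suppose that $F\rtimes_\phi\Z$ and $F'\rtimes_{\phi'}\Z$ are quasi-isometric. Then $\phi$ is fully irreducible and atoroidal if and only if $\phi'$ is fully irreducible and atoroidal.
\end{theorem}

The \emph{depth} of $\phi$ is the largest size of a properly nested chain of its attracting laminations, in the sense of \cite{BFH}. Depth is a commensurability invariant of the mapping torus \cite{DGGMU}, and Mutanguha conjectured that it is a quasi-isometry invariant \cite[Conjecture 5.5]{Mut2}. Theorem~\ref{T:pattern} gives the hyperbolic case of this second conjecture.

\begin{corollary}\label{C:depth}
If $G=F\rtimes_\phi\Z$ and $G'=F'\rtimes_{\phi'}\Z$ are hyperbolic and quasi-isometric, then $\phi$ and $\phi'$ have the same depth.
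\end{corollary}

\begin{proof}
We induct on $\rank F+\rank F'$. Suppose first that $G$ splits over $\Z$. Then so does $G'$, and the quasi-isometry matches the vertex groups of their JSJ trees up to quasi-isometry \cite{Bow}. The finitely generated normal subgroup $F$ acts minimally, hence cocompactly, on the JSJ tree of $G$. So each edge group has nontrivial image in $\Z$ and, being cyclic, meets $F$ trivially. The tree is therefore a $\phi$--invariant free splitting of $F$. The noncyclic vertex groups in $G$ are sub-mapping tori whose fibers are proper free factors, and these factors carry all the attracting laminations. Thus the depth of $G$ is the largest depth of such a vertex group. The same holds for $G'$, and induction applies.

Now suppose that $G$ does not split over $\Z$. The nonattracting subgroup system of a maximal lamination orbit carries exactly the attracting laminations outside that orbit. Hence the fibers of the members of $\cD(G)$ carry exactly the nonmaximal attracting laminations. So the depth of $G$ exceeds by one the largest depth of a member of $\cD(G)$, taken to be $0$ if there are no members. This is the recursion by which depth is computed in \cite{DGGMU}. These fibers are proper free factors (Lemma~\ref{L:factor}), so Theorem~\ref{T:pattern} and induction finish the proof.
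\end{proof}

For fibered $3$--manifolds, the analogue of Theorem~\ref{T:iwip} comes from Thurston's hyperbolization theorem, since a reducing curve produces a copy of $\Z^2$. For free groups, a reducible monodromy may well have a hyperbolic mapping torus. The topology of the boundary does not help either, since it is a Menger curve whenever $G$ does not split over $\Z$ \cite{KK}. Apart from hyperbolicity, the previously known geometric invariants of the monodromy concern invariant free splittings \cite{KK} and polynomial growth \cite{Macura,Mut2}. They do not distinguish among the groups in Theorem~\ref{T:pattern}.

Our proof uses the quasisymmetric structure of $\partial G$. We consider continuous functions on $\partial G$ whose squared oscillations, summed over well separated balls, diverge very slowly as the radii are allowed to shrink. Two points are equivalent if no such function separates them, and quasi-isometries preserve this relation. There are then four steps.
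\begin{enumerate}
\item Nonconstant functions of this kind exist (\S\ref{S:exist}). This uses the vanishing of the $\ell^2$--Betti numbers of $G$.
\item If $H$ is a sub-mapping torus of infinite index, the functions are constant on the frontier of each component of $\partial G\setminus\partial H$ (\S\ref{S:frontier}). This uses the vanishing of the first $\ell^2$--Betti number of $H$.
\item In the Cayley tree of $F$, $\ell^2$--cycles belonging to different equivalence classes are linearly independent (\S\ref{S:independence}). The space of all $\ell^2$--cycles has finite von Neumann dimension, so a class that carries many cycles has a large stabilizer. This is how subgroups are recovered from analysis.
\item Although a quasi-isometry need not respect fibers, the image of a sub-mapping torus always contains binary trees that stay close to the fiber of the target (\S\ref{S:trees}). These trees supply the cycles needed in (3).
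\end{enumerate}
The proof of Theorem~\ref{T:iwip} does not use \cite{DGGMU}.

Several of these ideas have precedents. The equivalence relation is modeled on the one defined by continuous $\ell^p$--cohomology, as studied by Bourdon and Kleiner \cite{BK}; for $p=2$ that relation has a single class in our groups. Our variation is a relaxed form of Mal\'y's \cite{Mal}. Limit functions whose squared oscillation is controlled by a measure, and the comparison of translates of such a function that have different punctures, appear in the recent proof of Cannon's conjecture \cite{OAI}. The arguments there rely on planarity, which we do not have. The density argument in \S\ref{S:frontier} is in the spirit of \cite{PT}.

We do not treat depth for nonhyperbolic groups, where the relative boundary need not be doubling. Also, step (2) needs an actual subgroup, so it does not apply to arbitrary quasi-isometric embeddings. This leaves the following open.

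\begin{question}
Let $G$ have fully irreducible atoroidal monodromy. Is every quasi-isometric embedding of a free-by-cyclic group into $G$ a quasi-isometry?
\end{question}

\section{Functions of slow variation}\label{S:setting}

From now on $G=F\rtimes_\phi\Z$ is hyperbolic and $h\colon G\to\Z$ is the projection. The group $G$ is torsion-free and one-ended, and all of its $\ell^2$--Betti numbers vanish \cite[Theorem 1.39]{Luck}. We write $\delta$ for the cellular coboundary. Since $G$ is nonamenable, a function on $G$ whose coboundary is in $\ell^2$ differs from a constant by an $\ell^2$ function. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{The boundary}
Generate $G$ by a basis of $F$ and a stable letter. Write $|g|$ for word length and $(\cdot|\cdot)$ for the Gromov product at $1$. Fix a visual metric $d(a,b)\asymp\theta^{(a|b)}$ of diameter $2$ on $\partial G$, where $0<\theta<1$. Changing the basepoint in the Gromov product gives
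\begin{equation}\label{E:scale}
d(ga,gb)\asymp\theta^{|g|-(a|g\inv)-(b|g\inv)}\,d(a,b).
\end{equation}
In particular $d(ga,gb)\ge c\,\theta^{|g|}d(a,b)$ for all $a,b$.

Balls $B(x,r)$ and annuli $\An(x;r,R)=\{y: r\le d(x,y)\le R\}$ are closed, and $\Lambda B(x,r)$ means $B(x,\Lambda r)$. The boundary is doubling: for some $D$, a ball of radius $R\ge r$ contains at most $C(R/r)^D$ points that are pairwise $r$ apart. There is also $L\ge2$ such that any two points of a ball $B$ are joined by a path in $LB$ \cite{BoK}. The group $G$ does not split over $\Z$ if and only if $\partial G$ has no local cut points \cite{Bow}. In that case no finite set separates $\partial G$, and we may choose $L$ so that any two points of $\An(x;r,2r)$ are joined by a path in $\An(x;r/L,Lr)$ \cite{Mackay}.

For $E\subset\partial G$, let $\hull(E)$ be the union of the geodesic lines with both endpoints in $E$. For a subset $H\subset G$, let $\partial H$ be its limit set. The \emph{shadow}
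\[O_R(g)=\{a\in\partial G:(a|g)\ge|g|-R\}\]
has diameter at most $C_R\theta^{|g|}$ and is nonempty for large $R$. If $g$ is within distance $R'$ of $\hull(E)$, then $E$ meets $O_R(g)$ for some $R$ depending only on $R'$.

\subsection{Mapping tori}\label{S:tori}
Represent $\phi$ by a graph map $f\colon\Gamma\to\Gamma$, where $\Gamma$ has no valence $1$ vertices, and let $X$ be the universal cover of its mapping torus. This contractible $2$--complex contains trees $T_n$, $n\in\Z$, and $F$--equivariant uniform quasi-isometries $f\colon T_n\to T_{n+1}$. It has one $2$--cell for each edge of each $T_n$. We identify $G$ with an orbit of vertices.

Given a closed set $E\subset\partial F$ with at least two points, let $X_E$ be the union of its convex hulls in the trees $T_n$. As observed by Mitra \cite{Mit}, the nearest point projections to these hulls coarsely commute with $f$. They therefore define a coarsely Lipschitz retraction onto $X_E$, and $X_E$ is quasiconvex. A sub-mapping torus $H$ acts cocompactly on $X_E$ when $E$ is the boundary of $H\cap F$. So $H$ is quasiconvex, and is itself a hyperbolic free-by-cyclic group. In particular $\partial H$ is connected.

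We allow chains in $X$ to have infinite support.

\begin{lemma}\label{L:cycles}
Every $1$--cycle in $T_n$ extends to a unique $2$--cycle in $X$. Every cell in the support of a $2$--cycle is uniformly close to a cell of the support one level higher, and to a cell of the support one level lower.
\end{lemma}
\begin{proof}
A $2$--chain is a sequence of $1$--chains $c_n$ in $T_n$. It is a cycle exactly when each $c_n$ is a cycle and $c_{n+1}=f_*c_n$. A homotopy inverse of $f$ lifts to maps $\bar f\colon T_{n+1}\to T_n$. Since trees have no $2$--cells, $\bar f_*$ and $f_*$ are mutually inverse on cycles. Both move supports a bounded distance in $X$.
\end{proof}

\subsection{Slow variation}
A \emph{gauge} is a nondecreasing unbounded function $\omega\colon\mathbb N\to[1,\infty)$ with $\omega(2n)=O(\omega(n))$ and $\omega(n)=o(n)$. Given countably many functions that tend to infinity, there is a gauge that is $O$ of each of them.

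\begin{defn}
A continuous real function $u$ on an open set $\Omega\subset\partial G$ has \emph{$\omega$--variation} if for each compact $Q\subset\Omega$ there are $\Lambda\ge1$ and $C,r>0$ such that, for all $n$,
\[\sum_i\osc(u,B_i)^2\le C\omega(n)\]
whenever the balls $B_i$ have centers in $Q$ and radii in $[\theta^n,r]$, and the balls $\Lambda B_i$ are pairwise disjoint. Let $\cV_\omega(G)$ be the space of such functions on $\Omega=\partial G$.
\end{defn}

When $\Omega=\partial G$ the upper bound on the radii can be dropped, since only boundedly many of the balls are large. A Lipschitz function of finitely many functions of $\omega$--variation again has $\omega$--variation.

\begin{lemma}\label{L:basic}
\leavevmode
\begin{enumerate}
\item The boundary map of a quasi-isometry $q\colon G\to G'$ identifies $\cV_\omega(G')$ with $\cV_\omega(G)$.
\item If $u\in\cV_\omega(G)$, then $\sum_{|g|\le n}\osc(u,O_R(g))^2=o(n^2)$ for every $R$.
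\end{enumerate}
\end{lemma}
\begin{proof}
The boundary map $q$ is quasisymmetric and bi-H\"older. For $B=B(x,r)$, let $B'$ be the smallest ball about $q(x)$ containing $q(B)$. Its radius is at least $cr^\kappa$ for a fixed $\kappa$, and for each $\Lambda$ there is $\Lambda'$ such that $\Lambda B'\subset q(\Lambda'B)$ for all $B$. As $\omega(2n)=O(\omega(n))$, this gives (1).

The shadows with $|g|=m$ lie in balls of radius $C\theta^m$, and the $\Lambda$--dilate of each of these meets boundedly many of the other dilates. So the balls fall into boundedly many families with disjoint dilates. The sum in (2) is therefore $O(n\omega(n))$.
\end{proof}

We will use part (2) together with the finitely supported cutoff functions
\[\chi_n(g)=\min\{1,\max\{0,2-|g|/n\}\},\]
which are $\frac1n$--Lipschitz and increase to $1$.

\section{Constructing nonconstant functions}\label{S:exist}

This section proves the following. Only the case $\cM=\emptyset$ is needed for Theorem~\ref{T:iwip}.

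\begin{theorem}\label{T:exist}
Suppose that $G$ does not split over $\Z$, and let $\cM$ be a malnormal system that meets $F$ in a free factor system. For every gauge $\omega$, some nonconstant function in $\cV_\omega(G)$ is constant on $\partial M$ for each $M\in\cM$.
\end{theorem}

If $\cM=\emptyset$, take $\Gamma$ to be the rose and put $Y=\emptyset$. Otherwise choose $f\colon\Gamma\to\Gamma$ with a proper invariant subgraph that realizes the free factor system and is a disjoint union of roses containing every vertex. Let $Y\subset X$ be the preimage of the mapping torus of this subgraph. By malnormality each $M\in\cM$ is the normalizer of $M\cap F$, so the members of $\cM$ are the stabilizers of the components of $Y$.

\subsection{Discrete functions of polynomial energy}

\begin{lemma}\label{L:tempered}
There is a nonconstant Lipschitz function $U$ on $X^{(0)}$ such that the $\ell^2$--norm of $\delta U$ on the ball of radius $n$ is bounded by a polynomial in $n$. It is harmonic if $Y=\emptyset$, and constant on each component of $Y$ otherwise.
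\end{lemma}
\begin{proof}
Let $\mathcal H$ be the space of real $\ell^2$ $1$--cochains that are coclosed if $Y=\emptyset$, or that vanish on $Y$ otherwise. The $\ell^2$--Betti numbers of $X$ and $Y$ vanish, hence so do those of the pair. Thus $\delta\mathcal H$ is dense in the space of $\ell^2$ $2$--cochains vanishing on $Y$.

We claim that $\delta$ is not bounded below on $\mathcal H$. Otherwise its image is closed, so for a $2$--cell $\sigma\not\subset Y$ we can solve $\delta\alpha=1_\sigma$ with $\alpha\in\mathcal H$. Modulo $\Z$ the cochain $\alpha$ is a cocycle, so $\alpha\equiv\delta\vartheta$ for some $\vartheta\colon X^{(0)}\to\R/\Z$. The function $e^{2\pi i\vartheta}$ has $\ell^2$ coboundary, and so tends to a constant at infinity. We may therefore take $\vartheta$ to be real valued and to tend to $0$. Then $\alpha-\delta\vartheta$ is integer valued and tends to $0$, so it has finite support. Its coboundary $1_\sigma$ must then vanish on every $2$--cycle. But Lemma~\ref{L:cycles}, applied to a line, gives a $2$--cycle with $\sigma$ in its support. This proves the claim.

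Choose unit vectors $\alpha_k\in\mathcal H$ with $\|\delta\alpha_k\|\to0$. After passing to a subsequence, there is an edge $e_0$ with $\sum_g\alpha_k(ge_0)^2\ge c$ for all $k$. Put
\[\gamma_k(e)=\sum_{g\in G}\alpha_k(ge_0)\,\alpha_k(ge).\]
Then $|\gamma_k|\le1$, $\gamma_k(e_0)\ge c$, and $\delta\gamma_k\to0$ pointwise. Like $\alpha_k$, the cochain $\gamma_k$ is coclosed or vanishes on $Y$. For each edge $e$, the function $g\mapsto\gamma_k(ge)$ is a matrix coefficient of the regular representation between vectors of norm at most one. The rapid decay property of hyperbolic groups \cite{dlH} says that the $\ell^2$--norms of all such coefficients on the ball of radius $n$ are bounded by a single polynomial in $n$. A pointwise subsequential limit of the $\gamma_k$ is thus a cocycle $\delta U$ of the required kind.
\end{proof}

Let $S_n$ be a maximal $\theta^n$--separated subset of $\partial G$, made into a graph by joining points at distance at most $2\theta^n$. The \emph{energy} of a function on $S_n$ is the sum of its squared differences along edges. For a continuum $E$, the set $S_n(E)=\{x\in S_n:d(x,E)\le\theta^n\}$ spans a connected subgraph. For $x\in S_n$, let $\hat x\in G$ be the point at distance $n$ along a geodesic ray from $1$ to $x$.

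\begin{lemma}\label{L:discrete}
There are disjoint nondegenerate continua $E_0,E_1$ and a constant $C_1$ with the following property. For all large $N$ there is a function on $S_N$, with energy bounded by a polynomial in $N$, that
\begin{itemize}
\item equals $0$ on $S_N(E_0)$ and $1$ on $S_N(E_1)$, and
\item is constant on $S_N(\partial M)$ whenever $M\in\cM$ and $\diam\partial M\ge C_1\theta^N$.
\end{itemize}
\end{lemma}
\begin{proof}
Normalize the function $U$ of Lemma~\ref{L:tempered} so that it takes the values $0$ and $1$. Adjacent points $x,y\in S_N$ have $\hat x,\hat y$ uniformly close, so $x\mapsto U(\hat x)$ has polynomially bounded energy.

Suppose first that $\cM\ne\emptyset$. Let $E_i$ be the limit set of a component of $Y$ on which $U=i$. If $x\in S_N(\partial M)$ and $\diam\partial M\ge C_1\theta^N$, then $\hat x$ is uniformly close to the component of $Y$ stabilized by $M$, and we replace $U(\hat x)$ by the value of $U$ on that component. Malnormality and quasiconvexity give $d(\partial M,\partial M')\ge c\min\{\diam\partial M,\diam\partial M'\}$ for distinct members, so this is unambiguous when $C_1$ is large. The energy remains polynomially bounded.

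Now suppose that $\cM=\emptyset$. Fix a large $R_0$, and let $o(x)$ be the oscillation of $U$ on the $R_0$--ball about $\hat x$. For $x\in S_n$ define $\sigma(x)\ge o(x)$ by
\[\sigma(x)^2=\sum_{m\ge n}\theta^{(m-n)/2}\sum_{y\in S_m\cap B(x,4\theta^n)}o(y)^2.\]
By doubling, $\sum_{x\in S_n}\sigma(x)^2$ is bounded by a polynomial in $n$.

\begin{claim}
Let $x\in S_n$ and let $N-n$ be large. An edge path in $S_N$ that starts at a point $p\in B(x,2\theta^n)$ and reaches distance $\theta^n/4$ from $p$ has a vertex $y$ with $|U(\hat y)-U(\hat x)|\le C\sigma(x)$.
\end{claim}
\begin{proof}[Proof of Claim]
Choose $t$ uniformly at random in $(0,\theta^n/4)$, and let $y$ be the first vertex at distance at least $t$ from $p$. For $n\le m\le N$ let $y_m$ be a point of $S_m$ nearest to $y$. Since $t\le d(p,y)\le t+2\theta^N$, the point $y_m$ takes any given value with probability at most $C\theta^{m-n}$. By Cauchy--Schwarz, the expectation of $o(y_m)$ is at most $C\theta^{(m-n)/4}\sigma(x)$. Finally, $|U(\hat y)-U(\hat x)|\le\sum_{m=n}^No(y_m)$ if $R_0$ is large enough.
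\end{proof}

Fix a small $\epsilon>0$. Call $g\in G$ \emph{good} if it is within $R_0$ of some $\hat x$ with $\sigma(x)\le\epsilon$. Every $g$ is within $R_0$ of $\hat x$ for some $x\in S_{|g|}$, so only polynomially many elements of the ball of radius $m$ are not good. By nonamenability, the simple random walk from a given point is at any particular element at time $m$ with exponentially small probability. Since $U$ is harmonic and Lipschitz, its expectation at time $m$, conditioned on the position being good, converges to its initial value. Hence there are $x_i\in S_{n_i}$, $i=0,1$, with
\[\sigma(x_i)\le\epsilon,\qquad U(\hat x_0)\le2\epsilon,\qquad U(\hat x_1)\ge1-2\epsilon.\]
As $\partial G$ is connected and locally connected, there are small arcs $E_i\subset B(x_i,\theta^{n_i})$ at distance at least $\frac13\max_i\theta^{n_i}$ from each other. Give the edge $xy$ of $S_N$ the length $|U(\hat x)-U(\hat y)|$. The claim applies at both ends of any edge path from $S_N(E_0)$ to $S_N(E_1)$, so such a path has length at least $\frac12$ if $\epsilon$ is small. Twice the distance from $S_N(E_0)$, truncated at $1$, is the required function.
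\end{proof}

\subsection{Rescaling}

\begin{proposition}\label{P:punctured}
There are a point $\xi\in\partial G$ and a nonconstant function $v$ of $\omega$--variation on $\partial G\setminus\{\xi\}$ that is constant on $\partial M\setminus\{\xi\}$ for each $M\in\cM$.
\end{proposition}
\begin{proof}
Let $u_N$ be the unique function of least energy satisfying the two conditions in Lemma~\ref{L:discrete}. Oscillations of $u_N$ are taken over points of $S_N$. There is $r_0>0$, depending on $E_0$ and $E_1$, such that
\begin{equation}\label{E:max}
\osc(u_N,B(x,r))\le\osc(u_N,\An(x;r,2r))\qquad\text{for }2\theta^N<r<r_0.
\end{equation}
Indeed, truncate $u_N$ on $B(x,2r)$ to the interval spanned by its values on the annulus. This does not increase the energy. It also preserves the two conditions, because each set occurring in them is connected, and so either misses $B(x,r)$, meets the annulus, or lies in $B(x,2r)$. The last case does not occur for $S_N(E_i)$. By uniqueness, the truncation changes nothing.

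Choose a convex increasing function $\psi$ on $[0,\infty)$ with $\psi(0)=0$, growing so fast that $w=e^{-\psi}$ satisfies
\begin{equation}\label{E:weight}
\lim_{\lambda\to\infty}\lambda^{2D}w(\lambda)=0\qquad\text{and}\qquad w\big(\omega(n)^{1/2D}\big)\le\theta^{Dn}\ \text{ for all }n.
\end{equation}
Convexity gives $w(a+b)\le w(a)w(b)$. Let $\mu_N$ be the measure that gives $x\in S_N$ the mass $\sum_{y\sim x}|u_N(x)-u_N(y)|^2$, and put
\[m_N(x,r)=\int w\big(d(x,y)/r\big)\,d\mu_N(y).\]
Choose $x_N\in\partial G$ and $r_N\in[\theta^N,2]$ at which the ratio
\[r^{1/\sqrt N}\,\osc(u_N,B(x,r))^2/m_N(x,r)\]
is at least half of its supremum. At $r=2$ this ratio is at least the reciprocal of a polynomial in $N$. For $r\le K\theta^N$ it is at most $C_K\theta^{\sqrt N}$, since any two points of $S_N\cap B(x,r)$ are joined by an edge path of length bounded in terms of $K$. Therefore $r_N/\theta^N\to\infty$.

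Apply an affine change to $u_N$ so that its minimum and maximum on $B(x_N,r_N)$ are $0$ and $1$, and rescale $\mu_N$ so that $m_N(x_N,r_N)=1$. Then $\mu_N(B(x_N,Rr_N))\le1/w(R)$ for every $R$, and
\begin{equation}\label{E:extremal}
\osc(u_N,B(x,r))^2\le2(r_N/r)^{1/\sqrt N}\,m_N(x,r)\qquad\text{for all $x$ and }r\in[\theta^N,2].
\end{equation}

\begin{claim}\label{C:annulus}
There is $t_0>0$ such that the following holds. Fix $R,\lambda\ge1$ and $0<t\le t_0$. If $N$ is large, $x\in B(x_N,Rr_N)$ and $r=tr_N$, then
\[\osc(u_N,B(x,r))^2\le C_R\,\lambda^{2D}\Big(\mu_N\big(\An(x;r/2L,2Lr)\big)+w(\lambda)\Big).\]
\end{claim}
\begin{proof}[Proof of Claim]
Take $t_0<\min\{1/L,r_0/2\}$ and put $r'=r/(2L\lambda)$. Any two points of $\An(x;r,2r)$ are connected by a chain of at most $C\lambda^D$ balls $B(x',r')$ with centers in $\An(x;r/L,Lr)$, in which consecutive balls share a point of $S_N$. By \eqref{E:max} and \eqref{E:extremal}, it suffices to show that each such center $x'$ and each $y\notin\An(x;r/2L,2Lr)$ satisfy
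\[w\big(d(x',y)/r'\big)\le C_R\,w(\lambda)\,w(s),\qquad\text{where }s=d(x_N,y)/r_N.\]
We always have $d(x',y)/r'\ge\lambda$, which settles the case $s\le2R+2$. If $s>2R+2$, then $d(x',y)\ge sr_N/2$, and so $d(x',y)/r'\ge2\lambda s\ge\lambda+s$.
\end{proof}

We now pass to subsequences freely. If $r_N$ is bounded below, put $g_N=1$ and $\Omega=\partial G$, and let $\xi$ be any point. If $r_N\to0$, choose $g_N$ on a ray from $1$ to $x_N$ with $\theta^{|g_N|}\asymp r_N$, let $\xi=\lim g_N\inv$, and put $\Omega=\partial G\setminus\{\xi\}$. For compact $Q\subset\Omega$ and large $N$, the products $(a|g_N\inv)$ with $a\in Q$ are bounded. By \eqref{E:scale}, $g_N$ scales distances on $Q$ by $r_N$ up to a bounded factor, and it maps $Q$ into a ball $B(x_N,R_Qr_N)$. Conversely, the sets $g_N\inv B(x_N,r_N)$ eventually lie in a fixed compact subset of $\Omega$.

The functions $v_N=u_N\circ g_N$ are defined on finite sets that become dense, because $r_N/\theta^N\to\infty$. The measures $(g_N\inv)_*\mu_N$ converge vaguely to a locally finite measure $\mu$ on $\Omega$. For $a\in Q$, $t\le t_Q$ and $\lambda\ge1$, Claim~\ref{C:annulus} gives
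\begin{equation}\label{E:limit}
\limsup_{N\to\infty}\osc(v_N,B(a,2t))^2\le C_Q\,\lambda^{2D}\Big(\mu\big(\An(a;t/C_Q,C_Qt)\big)+w(\lambda)\Big).
\end{equation}
The right side tends to $0$ if we let $t\to0$ and then $\lambda\to\infty$. So the $v_N$ are asymptotically equicontinuous, and they are locally bounded since $\Omega$ is connected. By the Arzel\`a--Ascoli argument, they subconverge locally uniformly to a continuous function $v$ on $\Omega$. The normalization on $B(x_N,r_N)$ makes $v$ nonconstant. For $M\in\cM$ we have $\diam(g_N\partial M)\ge C_1\theta^N$ for large $N$, so $v$ is constant on $\partial M\cap\Omega$.

The right side of \eqref{E:limit} bounds $\osc(v,B(a,t))^2$. Consider balls $B_i$ centered in $Q$, with small radii that are at least $\theta^n$, and with the balls $C_QB_i$ disjoint. There are at most $C\theta^{-Dn}$ of them, and their dilates lie in a fixed compact set $Q'\subset\Omega$. Taking $\lambda=\omega(n)^{1/2D}$ and using \eqref{E:weight}, we obtain
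\[\sum_i\osc(v,B_i)^2\le C_Q\,\omega(n)\big(\mu(Q')+C\big).\qedhere\]
\end{proof}

\subsection{Removing the puncture}

\begin{proof}[Proof of Theorem~\ref{T:exist}]
Suppose that the theorem fails, and let $v$ and $\xi$ be as in Proposition~\ref{P:punctured}. For $g\in G$ with $g\xi\ne\xi$, put $v'=v\circ g\inv$. For each $\epsilon>0$, the function
\[\max\Big\{0,\ \min\big\{|v-v(g\xi)|,\,|v'-v'(\xi)|\big\}-\epsilon\Big\}\]
vanishes near $\xi$ and near $g\xi$. So it extends to an element of $\cV_\omega(G)$ that is constant on each $\partial M$, and by assumption it is zero. Thus every $y\notin\{\xi,g\xi\}$ satisfies $v(y)=v(g\xi)$ or $v'(y)=v'(\xi)$. It follows that $v$ and $v'$ cannot both be injective on the same set of three such points.

Fix distinct points $y_1,y_2,y_3\notin G\xi$. For $x\in G$ let $V(x)$ be the median of $v(xy_1)$, $v(xy_2)$ and $v(xy_3)$. When $x$ is close to $\eta\in\partial G$, so are at least two of the points $xy_i$. Hence $V(x)\to v(\eta)$ as $x\to\eta\ne\xi$.

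Let $P$ be a Rips complex of $G$ with large parameter $\kappa$, and extend $V$ linearly over its simplices. Call a simplex \emph{exceptional} if $V$ takes at least three values on its vertices. If $x$ is a vertex of such a simplex, then $v\circ x$ is injective on some triple in the finite set $\{ay_i:|a|\le\kappa\}$. If $v\circ x$ and $v\circ x'$ are injective on the same triple, then $x(x')\inv$ fixes $\xi$, by the first paragraph. So the exceptional simplices lie in a bounded neighborhood of $\Stab(\xi)$, which is trivial or cyclic. They therefore accumulate at no more than two points of $\partial G$.

Choose a path $\gamma$ in $\partial G$ that avoids these points and $\xi$, and a number $t\notin V(G)$, with $v(\gamma(0))<t<v(\gamma(1))$. By \cite{BM}, $\partial G$ is a $Z$--set in $P\cup\partial G$, so there is a homotopy $\gamma_s$ with $\gamma_0=\gamma$ and $\gamma_s\subset P$ for $s>0$. For small $s>0$, the path $\gamma_s$ avoids the exceptional simplices, starts in $\{V<t\}$, and ends in $\{V>t\}$.

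On the nonexceptional simplices, $V$ factors through a simplicial map to the complete graph with vertex set $V(G)$. Each edge $[a,b]$ of this graph with $a<t<b$ contains one point lying over $t$. The signed number of times that $\gamma_s$ crosses this point does not depend on $s$, and these numbers add up to $1$. So some fixed edge $[a,b]$ is crossed for all small $s$. This gives pairs of adjacent vertices of $P$, with values $a$ and $b$, that converge to a point of $\gamma$. That contradicts the continuity of $V$ at this point.
\end{proof}

\section{Sub-mapping tori and frontiers}\label{S:frontier}

\begin{proposition}\label{P:frontier}
Suppose that $G$ does not split over $\Z$. There is a gauge $\omega_G$ such that the following holds for every gauge $\omega=O(\omega_G)$. Let $H$ be a sub-mapping torus of infinite index and $W$ a component of $\partial G\setminus\partial H$. Then $K=\Stab_H(W)$ is nonelementary, the frontier of $W$ is $\partial K$, and every $u\in\cV_\omega(G)$ is constant on $\partial K$.
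\end{proposition}
\begin{proof}
Since $H$ is quasiconvex of infinite index, $\partial G\setminus\partial H$ is nonempty, and $H$ acts on it freely, properly discontinuously and cocompactly \cite{Swe}. The components are open, so $K$ acts cocompactly on $W$, and hence the frontier of $W$ is $\partial K$. No finite set separates $\partial G$, so $K$ is nonelementary.

Any two independent elements of $K$ have powers $k_1,k_2$ that freely generate a quasiconvex subgroup $K'$, and attracting fixed points are dense in $\partial K$. So it suffices to show that $u$ is constant on $\partial K'$. There are only countably many choices of $H$, $k_1$ and $k_2$, so we may let the gauge depend on them.

Let $X_H$ be the Cayley $2$--complex of a finite presentation of $H$ whose generators include $k_1$ and $k_2$. Call the edges labeled $k_1$ or $k_2$ \emph{special}. We continue to measure lengths in $G$, and write $|e|$ and $\chi_n(e)$ for the values at the initial vertex of an edge $e$. Fix $y\in W$, and put $U(x)=u(xy)$ for $x\in H$. Since $y\notin\partial H$, the products $(y|x\inv)$ are bounded, so $xy\in O_R(x)$ for a fixed $R$. By Lemma~\ref{L:basic},
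\begin{equation}\label{E:all}
\sum_{|e|\le n}\delta U(e)^2=o(n^2).
\end{equation}
The special edges satisfy a much better estimate:
\begin{equation}\label{E:special}
\sum_{|e|\le n,\ e\text{ special}}\delta U(e)^2=O(\omega(n)).
\end{equation}
To see this, join $y$ to $k_iy$ by a path in $W$, and let $p$ be a point of the path. Choose $r_1$ so that $B(p,r_1)\subset W$ has pairwise disjoint $H$--translates. Let $\Lambda$ be the constant for $u$. By \eqref{E:scale}, if $r$ is small enough then for all $x\in H$ the ball $B_x=B(xp,Cr\theta^{|x|})$ satisfies
\[xB(p,r)\subset B_x\qquad\text{and}\qquad\Lambda B_x\subset xB(p,r_1).\]
Hence $\sum_{|x|\le n}\osc(u,xB(p,r))^2=O(\omega(n))$. Covering the path by finitely many such balls gives \eqref{E:special}.

Let $Z$ be the Hilbert $H$--module of $\ell^2$ $1$--cycles in $X_H$, and $Z_0$ the submodule of cycles supported on special edges. The first $\ell^2$--Betti number of $H$ vanishes, so the boundaries of $\ell^2$ $2$--chains are dense in $Z$. By the spectral theorem, these boundaries contain closed submodules of $Z$ of arbitrarily small von Neumann codimension. Intersecting with $Z_0$, we see that the boundaries lying in $Z_0$ are dense in $Z_0$.

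In the Cayley tree of $K'$, let $\beta$ be the unit flow from $1$ to infinity that splits evenly at each vertex. Let $\nu$ be its exit measure, which has no atoms and has support $\partial K'$. If $e_1$ is the edge from $1$ to $k_1$, then $z=e_1+k_1\beta-\beta$ lies in $Z_0$, and summing sphere by sphere gives
\[\langle z,\delta U\rangle=\int u\,d(k_1\nu)-\int u\,d\nu.\]
Choose $\ell^2$ $2$--chains $c_j$ with $z_j=\partial c_j\in Z_0$ and $\|z-z_j\|\le2^{-j}$. The function $b=|z|+\sum_j|z-z_j|$ is in $\ell^2$ and dominates $z$ and every $z_j$. Choose an increasing sequence $n_i$ such that $b$ has norm at most $4^{-i}$ on $\{|e|>n_i\}$, and require of the gauge that $\omega(n_{i+1})=O(4^i)$. This requirement does not involve $u$. By \eqref{E:special} and Cauchy--Schwarz, $\sum_eb(e)|\delta U(e)|<\infty$. Dominated convergence now gives
\[\langle z,\delta U\rangle=\lim_j\lim_n\,\langle z_j,\chi_n\,\delta U\rangle=\lim_j\lim_n\,\langle c_j,\delta(\chi_n\,\delta U)\rangle.\]
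Since $\delta U$ is a cocycle, $\|\delta(\chi_n\,\delta U)\|^2\le Cn^{-2}\sum_{|e|\le2n+C}\delta U(e)^2$, which tends to $0$ by \eqref{E:all}. So $\langle z,\delta U\rangle=0$.

We have shown that $\int u\,d\nu=\int u\,d(k_1\nu)$ for every $u\in\cV_\omega(G)$. This space is $G$--invariant, so $\int u\,d\nu=\int u\,d(k_1^m\nu)$ for all $m$. Letting $m\to\infty$ gives $\int u\,d\nu=u(k_1^+)$, where $k_1^+$ is the attracting fixed point of $k_1$. Applying this to $|u-u(k_1^+)|$ shows that $u$ is constant on $\partial K'$.
\end{proof}

\section{Cycles in the fiber}\label{S:fiber}

Let $\cE$ be a $G$--invariant subset of $\cV_\omega(G)$. Two points of $\partial G$ lie in the same \emph{$\cE$--class} if no function in $\cE$ separates them. The classes are closed and are permuted by $G$. By a \emph{binary tree} in $G$ we mean a quasi-isometric embedding of the vertex set of the infinite rooted binary tree.

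\begin{defn}
An $\cE$--class $E$ is \emph{thick} if some binary tree in $G$ lies within bounded distance of both $F$ and $\hull(E)$. Let $\cS(\cE)$ be the set of stabilizers in $G$ of the thick classes.
\end{defn}

If a class contains the limit set of a nonelementary subgroup $K$, then $K$ stabilizes it. Such a class is also thick, because $K\cap F$ contains a free subgroup of rank two that is quasiconvex in $G$.

\subsection{Independence of classes}\label{S:independence}
Let $T$ be the Cayley tree of $F$, and $Z(T)$ its space of $\ell^2$ $1$--cycles, so that $\dim_FZ(T)=\rank F-1$. Say that $z\in Z(T)$ \emph{belongs to} the class $E$ if its support lies within bounded distance of $\hull(E)$ in $G$, and its $\ell^2$--norm outside the $n$--ball of $T$ decays exponentially in $n$. Write $A_E$ for the stabilizer of $E$ in $F$.

\begin{lemma}\label{L:independent}
Let $E_1,\dots,E_m$ be classes in distinct $F$--orbits. For each $j$, let $Z_j$ be the closed $A_{E_j}$--submodule of $Z(T)$ generated by finitely many cycles belonging to $E_j$. Then
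\[\sum_j\dim_{A_{E_j}}Z_j\le\rank F-1.\]
\end{lemma}
\begin{proof}
List the generating cycles as $z_i$, $i\in I$, and let $E(i)$ be the class for which $z_i$ was chosen. Haagerup's inequality \cite{Haa} says that convolution by a function supported on the $n$--sphere of $F$ has operator norm at most $n+1$ times its $\ell^2$--norm. So for $a\in\ell^2(F\times I)$ the function $b=\sum|a(g,i)|\,|gz_i|$ is in $\ell^2$, and
\[\Psi\colon\ell^2(F\times I)\to Z(T),\qquad\Psi a=\sum_{g,i}a(g,i)\,gz_i\]
is a bounded $F$--equivariant operator. For $u\in\cE$, let $D_u$ be multiplication by $(g,i)\mapsto u(gE(i))$.

We claim that $D_u$ preserves $\ker\Psi$. Let $\Psi a=0$ and put $\zeta=\Psi D_ua$. Fix a large $R$. For an edge $e$ of $T$ with initial vertex $x$, choose $p_e\in O_R(x)$ and put $\rho(e)=\osc(u,O_R(x))$. If $e$ is in the support of $gz_i$, then $gE(i)$ meets $O_R(x)$, so $|u(gE(i))-u(p_e)|\le\rho(e)$. Therefore
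\[|\zeta(e)|=|\zeta(e)-u(p_e)\,\Psi a(e)|\le\rho(e)\,b(e).\]
Fix an edge $e_0$, and let $\psi$ be the indicator function of the half-tree into which it points. The cycle $\zeta$ pairs to zero with the coboundary of the finitely supported function $\psi\chi_n$. For large $n$ this gives
\[|\zeta(e_0)|\le\frac1n\sum_{|e|\le2n+1}|\zeta(e)|\le\frac{\|b\|}{n}\Big(\sum_{|e|\le2n+1}\rho(e)^2\Big)^{1/2},\]
with lengths measured in $G$. By Lemma~\ref{L:basic} the right side tends to $0$. So $\zeta=0$, as claimed.

Let $\Pi$ be the orthogonal projection onto $(\ker\Psi)^\perp$. The operators $D_u$ are self-adjoint, so they commute with $\Pi$. Hence the matrix entry of $\Pi$ between $(g,i)$ and $(g',i')$ vanishes unless $gE(i)=g'E(i')$. Put $I_j=\{i:E(i)=E_j\}$. The set of pairs $(g,i)$ with $gE(i)=E_j$ is $A_{E_j}\times I_j$. So $\Pi$ preserves $\ell^2(A_{E_j}\times I_j)$, and acts on it as the projection onto the orthogonal complement of the kernel of the restriction of $\Psi$. The sum of the diagonal entries of $\Pi$ at the pairs $(1,i)$ with $i\in I_j$ is therefore $\dim_{A_{E_j}}Z_j$. The same sum over all $i\in I$ is the $F$--dimension of the closure of the image of $\Psi$, which is at most $\rank F-1$.
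\end{proof}

\begin{proposition}\label{P:thick}
There are finitely many $F$--orbits of thick classes. The stabilizer $H$ of a thick class $E$ is a sub-mapping torus with $\partial H\subset E$, and every binary tree within bounded distance of $F$ and $\hull(E)$ has its limit set in $\partial H$. If $\cE$ contains a nonconstant function, then $\cS(\cE)$ is a malnormal system, and its members have infinite index.
\end{proposition}
\begin{proof}
Let $\tau$ be such a binary tree, and put $A=A_E$. After a bounded perturbation, $\tau$ takes values in $F$. It is then a quasi-isometric embedding into $T$, because $F\to G$ is Lipschitz and proper. Below any vertex of the binary tree, consider the unit flow that comes in from infinity through one child and goes out through the other, splitting evenly at all later vertices. Send each edge to a geodesic segment in $T$. The image of the flow is a cycle belonging to $E$. It is nonzero because the two halves have disjoint limit sets in $\partial T$.

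Suppose that some limit point of $\tau$ in $\partial T$ is not a limit point of $A$. Then a small half-tree around this point has pairwise disjoint $A$--translates. It contains arbitrarily many of the cycles above with pairwise disjoint supports. Any $k$ of them generate an $A$--module of dimension $k$, contradicting Lemma~\ref{L:independent}. So $A$ is nonabelian, and $\tau$ stays within bounded distance of its minimal subtree $T_A$.

Let $\Theta$ be a finite connected subgraph of $T_A/A$ with nonabelian fundamental group $A'\le A$, and let $\widetilde\Theta\subset T$ be the $A'$--invariant lift. It lies within bounded distance of $\hull(E)$, because $A'$ preserves $\hull(E)$ and acts cocompactly on $\widetilde\Theta$. The $\ell^2$--cycles of $\widetilde\Theta$ form an $A'$--module of dimension $\rank A'-1$. This module is generated by the orthogonal projections $e-\delta\Delta\inv\partial e$ of finitely many edges $e$, where $\Delta$ is the Laplacian of $\widetilde\Theta$. By nonamenability, $\Delta\inv$ exists and is given by a geometric series, so these projections decay exponentially and belong to $E$. Distinct $A$--translates of $\widetilde\Theta$ are disjoint, so the $A$--module they generate also has dimension $\rank A'-1$. Letting $\Theta$ grow and applying Lemma~\ref{L:independent}, we obtain
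\[\sum_E(\rank A_E-1)\le\rank F-1,\]
where $E$ runs over representatives of the $F$--orbits of thick classes. Each term is at least $1$. So there are finitely many orbits, and each $A_E$ is finitely generated.

Since $F$ is normal, $G$ permutes the thick classes and their finitely many $F$--orbits. Hence $H\not\le F$, and $H$ is a sub-mapping torus. The infinite closed $H$--invariant set $E$ contains $\partial H$. As $A$ acts cocompactly on $T_A$, the limit set of $\tau$ in $\partial G$ lies in $\partial H$. Stabilizers of distinct thick classes have disjoint limit sets, and so intersect trivially. Finally, if $\cE$ contains a nonconstant function, then $\partial H\subset E\ne\partial G$, so $H$ has infinite index.
\end{proof}

\subsection{Trees of bounded height}\label{S:trees}
Let $G'=F'\rtimes\Z$ be another hyperbolic free-by-cyclic group, with projection $h'$ and complex $X'$, and let $q\colon G\to G'$ be a quasi-isometry.

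\begin{proposition}\label{P:trees}
Let $H\le G$ be a sub-mapping torus. Every nonempty open subset of $\partial H$ contains the limit set of a binary tree $\tau$ in $H$ for which $h'\circ q\circ\tau$ is bounded.
\end{proposition}
\begin{proof}
The complexes $X$ and $X'$ are contractible and cocompact. So $q$ and a quasi-inverse induce chain maps, each sending a cell to a finite chain uniformly close to its image, and the compositions are chain homotopic to the identity with bounded displacement. There are no $3$--cells, so these chain maps are mutually inverse on $2$--cycles. Hence, for every $2$--cycle $c$ in $X$, the support of its image is at uniformly bounded Hausdorff distance from the image under $q$ of the support of $c$.

Take a line in the minimal subtree of $H\cap F$ in $T_0$, and extend it to a $2$--cycle $c$. The support of $c$ is at finite Hausdorff distance from $X_E$, where $E$ is the pair of endpoints of the line. It is therefore at finite Hausdorff distance from a subset $\cL\subset H$, which is quasiconvex by \S\ref{S:tori}. We may assume that $1\in\cL$. Since $H\cap F$ is nonabelian, $\cL$ is not coarsely dense in $H$, and so $\partial\cL\ne\partial H$. Applying Lemma~\ref{L:cycles} in $X'$ to the images of the translates of $c$, we get a constant $C_2$ such that for all $g\in H$ and $m\in\Z$ there is $\ell\in\cL$ with
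\begin{equation}\label{E:return}
|h'q(g\ell)-m|\le C_2\qquad\text{and}\qquad|\ell|\le C_2\big(1+|h'q(g)-m|\big).
\end{equation}

Fix distinct points $a_0,a_1,a_2,a_3\in\partial H$ with $a_0\notin\partial\cL$. There are elements $b_1,b_2,b_3\in H$ with $b_i$ arbitrarily close to $a_i$ and $b_i\inv$ arbitrarily close to $a_0$. So for some constant $C_3$ we may take the $b_i$ as long as we like while keeping
\[(b_i|b_j)\le C_3\ \text{ for }i\ne j,\qquad(b_i\inv|\ell)\le C_3\ \text{ for all }\ell\in\cL.\]
After enlarging $C_3$, every $x\in H$ satisfies $(x\inv|b_i)\le C_3$ for at least two indices $i$.

Choose a root $x_0\in H$ and put $m=h'q(x_0)$. Suppose that a vertex $x$ with $|h'q(x)-m|\le C_2$ has been constructed. For each of two indices $i$ as above, give $x$ the child $xb_i\ell$, where $\ell$ is provided by \eqref{E:return} for $g=xb_i$. The children again satisfy the height bound, and their distance from $x$ is bounded independently of $x$.

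The Gromov product at $x$ of its two children, or of a child and the parent, or of a child and $1$, is bounded in terms of $C_3$ and the hyperbolicity constant. Each edge has length at least $\min_i|b_i|-C_3$. If the $b_i$ are long enough, the local-to-global principle for quasigeodesics shows that we have constructed a binary tree. It also shows that the limit set lies in a shadow $O_R(x_0)$, with $R$ independent of $x_0$. A suitable choice of $x_0$ puts the limit set in the given open set.
\end{proof}

\begin{corollary}\label{C:invariant}
For every gauge $\omega$ there is a bijection $H\mapsto H'$ from $\cS(\cV_\omega(G))$ to $\cS(\cV_\omega(G'))$ with $q(\partial H)=\partial H'$.
\end{corollary}
\begin{proof}
By Lemma~\ref{L:basic}, $q$ sends classes to classes. Let $E$ be a thick class with stabilizer $H$. If $\tau$ is as in Proposition~\ref{P:trees}, then $q\circ\tau$ is a binary tree within bounded distance of $F'$ and of $\hull(q(E))$. So $q(E)$ is thick; let $H'$ be its stabilizer. By Proposition~\ref{P:thick}, the limit set of $q\circ\tau$ lies in $\partial H'$. These limit sets are dense in $q(\partial H)$, so $q(\partial H)\subset\partial H'$. The same argument applies to a quasi-inverse of $q$.
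\end{proof}

\section{Full irreducibility and the canonical system}

\begin{lemma}\label{L:empty}
Suppose that $G$ does not split over $\Z$ and that $\omega=O(\omega_G)$. Then $\phi$ is fully irreducible if and only if $\cS(\cV_\omega(G))$ is empty.
\end{lemma}
\begin{proof}
By Theorem~\ref{T:exist} and Proposition~\ref{P:thick}, the members of $\cS(\cV_\omega(G))$ are sub-mapping tori of infinite index. If $\phi$ is fully irreducible there are none \cite[Theorem 4.3]{Mut1}. Otherwise, a periodic proper free factor gives such a subgroup. By Proposition~\ref{P:frontier}, some class then contains the limit set of a nonelementary subgroup, and is therefore thick.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:iwip}]
Call the two groups $G$ and $G'$, and suppose that $\phi$ is fully irreducible and atoroidal. Then $G$ is hyperbolic and $\partial G$ is a Menger curve \cite{Bri,KK}. The same is then true of $G'$. So $\phi'$ is atoroidal, and neither group splits over $\Z$. Choose a gauge that is both $O(\omega_G)$ and $O(\omega_{G'})$. Lemma~\ref{L:empty} and Corollary~\ref{C:invariant} show that $\phi'$ is fully irreducible.
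\end{proof}

It remains to identify $\cS(\cV_\omega(G))$ with $\cD(G)$.

\begin{lemma}\label{L:factor}
Every malnormal system $\cM$ meets $F$ in a proper free factor system, and lies below a maximal malnormal system.
\end{lemma}
\begin{proof}
We use the following consequence of \cite[Theorem 4.3]{GL}. If a finitely generated free group is one-ended relative to a finite malnormal family of proper finitely generated subgroups, then every automorphism preserving the conjugacy classes of these subgroups has a nontrivial periodic conjugacy class. Indeed, some power acts by conjugation on each edge group and each rigid vertex group of the canonical relative JSJ decomposition, and on the boundary subgroups of its surface vertices.

The groups $M\cap F$ form finitely many $F$--conjugacy classes, and this family is malnormal and $\phi$--invariant. Each factor of the smallest free factor system carrying the family is $\phi$--periodic, and is one-ended relative to the members it contains. Since $\phi$ is atoroidal, the factor must itself be a member. Finally, $M$ is the normalizer of $M\cap F$. So $M\cap F\ne F$, and chains of malnormal systems have bounded length because chains of free factor systems do.
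\end{proof}

\begin{proposition}\label{P:identify}
If $G$ does not split over $\Z$ and $\omega=O(\omega_G)$, then $\cS(\cV_\omega(G))=\cD(G)$.
\end{proposition}
\begin{proof}
Write $\cS=\cS(\cV_\omega(G))$. For a maximal system $\cM_j$, let $\cE_j$ consist of the functions in $\cV_\omega(G)$ that are constant on the limit set of each member of $\cM_j$. By Lemma~\ref{L:factor} and Theorem~\ref{T:exist}, it contains a nonconstant function. So $\cS(\cE_j)$ is a malnormal system, and it lies above both $\cM_j$ and $\cS$. By maximality it equals $\cM_j$. This holds for every $j$, so $\cS\sqsubseteq\cD(G)$.

For the reverse relation, it suffices to show that every $u\in\cV_\omega(G)$ is constant on $\partial H$ for each $H\in\cD(G)$. Suppose that some $u$ is not. By Proposition~\ref{P:frontier}, we may define $\bar u$ to equal $u$ on $\partial H$ and to be constant on the closure of each component of $\partial G\setminus\partial H$. The oscillation of $\bar u$ along any path is at most that of $u$. So $\osc(\bar u,B)\le\osc(u,LB)$ for every ball $B$, and $\bar u\in\cV_\omega(G)$. Let $\cE$ be the $G$--orbit of $\bar u$. By Proposition~\ref{P:thick} and Lemma~\ref{L:factor}, $\cS(\cE)\sqsubseteq\cM_j$ for some $j$.

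The conjugates of $H$ have pairwise disjoint connected limit sets. Call two of them \emph{adjacent} if their limit sets are not separated by the limit set of a third. Let $H_1$ and $H_2$ be adjacent. Let $W_1$ be the component of $\partial G\setminus\partial H_1$ containing $\partial H_2$, and define $W_2$ symmetrically. For every conjugate $H_3$ of $H$, including $H_1$ and $H_2$, the frontiers of $W_1$ and $W_2$ lie in the closure of a single component of $\partial G\setminus\partial H_3$. So the two frontiers lie in one $\cE$--class. This class is thick, and is stabilized by the nonelementary groups $\Stab_{H_i}(W_i)$. Thus some member of $\cM_j$ meets both $H_1$ and $H_2$ nontrivially. Since $\cD(G)\sqsubseteq\cM_j$, malnormality implies that this member contains both.

Only finitely many of these limit sets separate two given ones. Otherwise, since their diameters tend to zero by quasiconvexity, a sequence of separating ones would converge to a point, and this would be a cut point of $\partial G$. By induction on the number of separating sets, any two conjugates of $H$ are joined by a chain of adjacent ones. So a single member of $\cM_j$ contains every conjugate of $H$. This is impossible for a proper malnormal subgroup.

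Hence $\cD(G)\sqsubseteq\cS$, and the two malnormal systems are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:pattern}]
Choose a gauge that is both $O(\omega_G)$ and $O(\omega_{G'})$. Proposition~\ref{P:identify} and Corollary~\ref{C:invariant} give a bijection $H\mapsto H'$ from $\cD(G)$ to $\cD(G')$ with $q(\partial H)=\partial H'$. These subgroups are quasiconvex, so $q(H)$ and $H'$ are both at finite Hausdorff distance from $\hull(\partial H')$. The last assertion follows from Lemma~\ref{L:empty}.
\end{proof}

\end{document}
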